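\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\UP}{\mathrm{UP}}
\newcommand{\BQP}{\mathrm{BQP}}

\begin{document}

\title{Tardos' Conjecture: The Optimal Error, and $\cP\neq\NP\cap\coNP$ Relative to a Random Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Boolean function with short certificates for both of its values has a shallow decision tree. In 1989 Tardos conjectured that this principle extends to random oracles, so that the query analogues of $\cP$ and $\NP\cap\coNP$ coincide. Smyth proved a finite form of the conjecture, for a single function whose certificates may fail on a small fraction of the inputs. This paper determines the optimal error in the finite form and refutes the oracle form. For a single function, certificates with error $\delta$ give a tree of quadratic depth with any fixed error above $(1+\sqrt2)\delta$. Every fixed error below both this value and $1/2$ can require exponential depth. For many functions at once, the certificates can all be valid on almost every input while shallow trees are almost never all correct. Consequently, $\cP\neq\NP\cap\coNP$ relative to a random oracle with probability one, which answers a question going back to Bennett and Gill. The separating language lies in $\UP\cap\coNP$ and is hard even for quantum algorithms with quantum advice.
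\end{abstract}

\section{Introduction}

\IEEEPARstart{R}{andom} oracles measure the power of a computational model on data that have no designed structure. Bennett and Gill \cite{BG} proved that $\cP$, $\NP$ and $\coNP$ are distinct relative to a random oracle, and the whole polynomial hierarchy is now known to be infinite in this setting \cite{HRST}. The comparison of $\cP$ with $\NP\cap\coNP$ has resisted these methods. The two classes differ relative to a random \emph{permutation}, even when $\cP$ is replaced by quantum polynomial time \cite{BBBV}, because a permutation guarantees that a preimage exists and is unique. Independent random bits offer no such guarantee.

\subsection{Previous Works and Motivations}

Blum and Impagliazzo \cite{BI}, Hartmanis and Hemachandra \cite{HH}, and Tardos \cite{Tardos} showed that the decision tree depth of a Boolean function is at most the product of its two certificate complexities. Thus, if two nondeterministic polynomial-time machines accept complementary languages under \emph{every} oracle, polynomially many deterministic queries decide the language. Tardos conjectured that the query analogues of $\cP$ and $\NP\cap\coNP$ also coincide under a random oracle. This would explain why the classes had not been separated, since no query lower bound could separate them.

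The conjecture leads to a finite problem about certificates that are valid on most inputs. Kahn, Saks and Smyth \cite{KSS} derived a dual form of Reimer's inequality \cite{Reimer} and used it to prove a related conjecture of Rudich. Smyth \cite{Smyth02,Smyth11} then solved the finite problem: for each $\epsilon>0$ there is a $\delta>0$ such that certificates with error $\delta$ give a tree of quadratic depth with error $\epsilon$. In the quantitative form quoted in \cite{AA}, $\delta$ is of order $\epsilon^3$. The consequence for random oracles is a simulation on \emph{most} instances \cite{AA}. It does not decide a language on all instances.

Two questions remain: \emph{1) How much must the error grow when certificates are converted into a tree? 2) If the certificates of many functions fail only on one small set, can the errors of their trees also be confined to one small set?} The second question is the one that matters for languages. To the best of the author's knowledge, neither has been answered.

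\subsection{Contributions}

This paper answers both questions.

\begin{itemize}
\item For one function, the optimal growth factor of the error is $1+\sqrt2$. The upper bound holds for every finite product measure, and the matching lower bound holds for uniform bits.

\item For many functions, the answer is negative. A family on $N$ bits is constructed whose certificates have size $O(\log^2N)$ and are all valid with probability $1-N^{-\Omega(1)}$. Trees of depth $N^{c}$, for a constant $c>0$, are all correct with probability only $N^{-\Omega(1)}$.

\item With probability one over a random oracle $\cO$,
\[
\UP^{\cO}\cap\coNP^{\cO}\not\subseteq\BQP^{\cO}/\mathrm{qpoly}.
\]
In particular, $\cP^{\cO}\neq\NP^{\cO}\cap\coNP^{\cO}$. The lower bound counts only queries, so the oracle form of Tardos' conjecture is false.
\end{itemize}

Several ingredients come from earlier work. Combining greedy queries with the dual inequality is Smyth's method. The new steps here are to track a covariance and to optimize the resulting error exactly. The separation uses an approximate version of the census technique \cite{Mahaney,FF}, together with the set sketch of Juels and Sudan \cite{JS} as refined in \cite{DORS}. The new observation is that such a sketch, supplied as the instance, turns an approximate census into an exact answer. Codes were combined with random oracles in a different way in \cite{YZ}, for a search problem. The treatment of quantum advice follows Aaronson \cite{Aaronson}.

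\subsection{Organization and Notations}

Section II fixes the model. Sections III and IV treat one function and many functions, respectively. Section V concludes, and the longer proofs are in the Appendix.

\emph{Notations}: $\mathbb{P}$ and $\mathbb{E}$ stand for probability and expectation, $\triangle$ is the symmetric difference, and $x^+=\max\{x,0\}$. Two constants recur:
\begin{equation}\label{const}
\theta=\frac{\sqrt2-1}{2},\qquad \kappa=1+\theta=\frac{1+\sqrt2}{2}.
\end{equation}
They satisfy $2\theta\kappa=1/2$ and $1/\theta<5$.

\section{Computational Model}

\subsection{Certificates and Decision Trees}

Let $\mu$ be a product probability measure on a finite set $\Omega=\Omega_1\times\cdots\times\Omega_N$. A \emph{term} prescribes the values of some coordinates and is identified with the set of points that satisfy it. Its \emph{width} is the number of prescribed coordinates. A \emph{$k$-DNF} is a union of terms of width at most $k$.

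A decision tree reads coordinates adaptively. Each leaf $\rho$ is a term. If $\mu(\rho)>0$, the conditional measure $\mu_\rho$ is a product measure on the unread coordinates. Leaves of probability zero are ignored.

\subsection{Error Metrics}

For $f:\Omega\to\{0,1\}$, let $D_\epsilon(f)$ be the least depth of a tree that differs from $f$ with probability at most $\epsilon$. For $j\in\{0,1\}$, let $C^j_\delta(f)$ be the least $k$ for which some $k$-DNF $A$ satisfies
\begin{equation}
\mu\big(A\triangle f^{-1}(j)\big)\le\delta .
\end{equation}
These are the measures of \cite{Smyth11}. Given a family $\{f_y\}$ and one tree for each $y$, the \emph{simultaneous error} is the probability that at least one tree is wrong.

\subsection{Oracle Algorithms}

A random oracle $\cO$ assigns an independent uniform bit to every binary string. The class $\UP$ consists of the languages of nondeterministic polynomial-time machines having at most one accepting path on each input. In $\BQP^{\cO}/\mathrm{qpoly}$, a polynomial-time quantum oracle machine receives an advice state on polynomially many qubits and errs with probability at most $1/3$ on every input. The state may depend on the input length and on all of $\cO$. This class contains $\cP^{\cO}$, $\BQP^{\cO}$ and $\cP^{\cO}/\mathrm{poly}$.

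The lower bound is proved for a stronger model. A \emph{$Q$-algorithm} for a finite family $\{f_y\}$ has one quantum circuit for each $y$. The circuits are chosen independently of the oracle and may use arbitrary gates. Each makes at most $Q$ queries and receives a $Q$-qubit advice state. The algorithm \emph{solves} the family on $\cO$ if some advice state, the same for all $y$, makes each circuit output $f_y(\cO)$ with probability at least $2/3$.

\section{Approximation of a Single Function}

This section builds a tree on whose leaves two given DNFs have almost no negative correlation, and then bounds the error at such a leaf.

\subsection{Removing Negative Correlation}

For $A,B\subseteq\Omega$, let $A\diamond B$ be the set of pairs $(x,x')$ for which there are terms $t,t'$ on disjoint sets of coordinates with $x\in t\subseteq A$ and $x'\in t'\subseteq B$.

\begin{lemma}[Kahn--Saks--Smyth \cite{KSS}; see also \cite{GR}]\label{dual}
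For every finite product probability space and all events $A,B$,
\begin{equation}
(\mu\times\mu)(A\diamond B)\le\mu(A\cap B).
\end{equation}
\end{lemma}

For a leaf $\rho$, define
\begin{equation}
\Gamma(\rho)=\mu_\rho(A)\mu_\rho(B)-\mu_\rho(A\cap B).
\end{equation}

\begin{lemma}\label{decor}
Let $A$ be a $k_1$-DNF, let $B$ be a $k_0$-DNF, and let $L\ge1$ be an integer. There is a tree of depth at most $k_1(L-1)$ such that the leaf $\rho$ reached by a random input satisfies $\mathbb{E}[\Gamma(\rho)^+]\le k_0/L$.
\end{lemma}

\begin{IEEEproof}
For each $x\in A$, fix a term $t(x)$ of the DNF $A$ that contains $x$. Fix $t'(x')$ for each $x'\in B$ in the same way. Let $\mathcal{T}_0$ be the tree that reads nothing. The tree $\mathcal{T}_{i+1}$ extends each leaf $\rho$ of $\mathcal{T}_i$ with $\Gamma(\rho)>0$ as follows.

Draw $x,x'$ independently from $\mu_\rho$, and apply Lemma~\ref{dual} to the unread coordinates. With probability at least $\Gamma(\rho)$, one has $x\in A$ and $x'\in B$, and the terms $t(x)$ and $t'(x')$ share an unread coordinate. By averaging, there is a fixed $x\in A\cap\rho$ for which this event has probability at least $\Gamma(\rho)$ over $x'$. Read all unread coordinates of this $t(x)$.

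For $x'\in B$, let $\Phi_i(x')$ count the coordinates of $t'(x')$ that $\mathcal{T}_i$ does not read on input $x'$. Put $\Phi_i=0$ outside $B$. If $\rho_i$ is the random leaf of $\mathcal{T}_i$, the construction gives
\begin{equation}
\mathbb{E}[\Phi_i]-\mathbb{E}[\Phi_{i+1}]\ge\mathbb{E}[\Gamma(\rho_i)^+].
\end{equation}
Since $0\le\Phi_i\le k_0$, the right-hand side is at most $k_0/L$ for some $i\le L-1$. The depth of $\mathcal{T}_i$ is at most $k_1i$.
\end{IEEEproof}

\subsection{The Optimal Error}

The next lemma holds in any probability space.

\begin{lemma}\label{leaf}
Let $A,B$ be events and let $f$ be Boolean. Put
\begin{align*}
\Delta&=\mathbb{P}\big(A\triangle f^{-1}(1)\big)+\mathbb{P}\big(B\triangle f^{-1}(0)\big),\\
\Gamma&=\mathbb{P}(A)\mathbb{P}(B)-\mathbb{P}(A\cap B).
\end{align*}
Then $\min_{j}\mathbb{P}(f=j)\le\kappa\Delta+5\Gamma^+$.
\end{lemma}

\begin{IEEEproof}
See Appendix~\ref{app_leaf}.
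\end{IEEEproof}

\begin{theorem}\label{upper}
Let $\delta_0,\delta_1\ge0$, $\gamma>0$ and $\epsilon=\kappa(\delta_0+\delta_1)+\gamma$. Every Boolean function on a finite product probability space satisfies
\begin{equation}
D_\epsilon(f)\le\frac5\gamma\,C^0_{\delta_0}(f)\,C^1_{\delta_1}(f).
\end{equation}
\end{theorem}

\begin{IEEEproof}
Let $A$ and $B$ attain $k_1=C^1_{\delta_1}(f)$ and $k_0=C^0_{\delta_0}(f)$. Take the tree of Lemma~\ref{decor} with $L=\lfloor5k_0/\gamma\rfloor+1$. Its depth is at most $5k_0k_1/\gamma$. Label each leaf with the more likely value of $f$ there. Applying Lemma~\ref{leaf} to each $\mu_\rho$ and averaging bounds the error by $\kappa(\delta_0+\delta_1)+5k_0/L\le\epsilon$.
\end{IEEEproof}

For example, $D_\epsilon(f)\le(26/\epsilon)\,C^0_{\epsilon/3}(f)\,C^1_{\epsilon/3}(f)$. When $\delta_0=\delta_1=\delta$, every error above $(1+\sqrt2)\delta$ is attainable. This factor cannot be reduced.

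\begin{theorem}\label{sharp}
Fix $\delta>0$ and $0\le\epsilon<\min\{1/2,(1+\sqrt2)\delta\}$. For every sufficiently large $w$, there is a function $f$ of uniform bits with
\begin{equation}
C^0_\delta(f),\,C^1_\delta(f)\le w+O(1),\qquad D_\epsilon(f)>2^{w/2}.
\end{equation}
\end{theorem}

\begin{IEEEproof}
See Appendix~\ref{app_sharp}.
\end{IEEEproof}

\section{Simultaneous Approximation and Random Oracles}

The construction in this section rests on the following idea. A random oracle hides a small set whose size is known approximately. A nondeterministic machine can therefore guess most of the set, although it cannot be sure of having all of it. An instance is a short sketch of a large subset. From \emph{any} valid guess, the machine decodes the only subset that the sketch could describe, and then checks that subset by direct queries. All valid guesses thus give the same answer. The sketch, however, is too short to let a machine without such a guess find the subset.

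\subsection{Hidden Sets and Their Sketches}

For each \emph{level} $n\ge12$, put
\begin{equation}\label{params}
h=27n,\quad m=8h,\quad r=4h,\quad p=9h\,2^{-n}.
\end{equation}
Identify $\{0,1\}^n$ with the field $\mathbb{F}$ of order $2^n$, which can be constructed deterministically in polynomial time \cite{Shoup}.

A \emph{cell} is a pair $(b,u)\in\{0,1\}^n\times\mathbb{F}$. Assign $n$ oracle bits to each cell, at efficiently computable addresses that are distinct over all cells and levels. Level $n$ thus uses $N=n4^n$ bits. A cell is \emph{marked} if its bits represent an integer below $9h$. Cells are marked independently with probability $p$. Define
\begin{equation}
S_b=\{u\in\mathbb{F}:(b,u)\text{ is marked}\}.
\end{equation}
Level $n$ is \emph{good} if $8h\le|S_b|\le10h$ for every $b$. Each $|S_b|$ is binomial with mean $9h$, so the Chernoff bound gives
\begin{equation}\label{good}
\mathbb{P}(\text{level $n$ is not good})\le2^n\cdot2e^{-h/27}=2(2/e)^n.
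\end{equation}

For an $m$-element set $T\subseteq\mathbb{F}$, write
\begin{equation}
\chi_T(X)=\prod_{u\in T}(X-u)=X^m+\sum_{i=1}^m s_iX^{m-i}.
\end{equation}
The \emph{sketch} of $T$ is $\sigma(T)=(s_1,\dots,s_r)\in\mathbb{F}^r$. The \emph{listing} of $T$ is the $mn$-bit string of its elements in increasing order. The sketch is half as long as the listing.

\begin{lemma}[cf.\ \cite{JS,DORS}]\label{decode}
There is a deterministic polynomial-time decoder whose input is a vector $s\in\mathbb{F}^r$ and an $m$-element set $\Lambda\subseteq\mathbb{F}$, with the following properties.
\begin{enumerate}
\item It returns either $\bot$ or an $m$-element set with sketch $s$.
\item If $|T|=m$, $\sigma(T)=s$ and $|\Lambda\setminus T|\le r/2$, it returns $T$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Let $\pi_s(X)=X^m+\sum_{i=1}^rs_iX^{m-i}$. The decoder seeks a polynomial $g$ of degree less than $m-r$ that agrees with $\pi_s$ on all but at most $r/2$ points of $\Lambda$. The Reed--Solomon code of length $m$ and dimension $m-r$ has distance $r+1$. Hence there is at most one such $g$, and the algorithm of \cite{WB} finds it if it exists.

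The decoder then factors $\pi_s-g$, which takes deterministic polynomial time in characteristic two \cite{Berlekamp}. If there are $m$ distinct roots in $\mathbb{F}$, it returns the set of roots. In every other case it returns $\bot$.

The first property holds because $\deg g<m-r$. For the second, the polynomial $g=\pi_s-\chi_T$ has degree less than $m-r$ and agrees with $\pi_s$ on $\Lambda\cap T$. It is therefore the polynomial found.
\end{IEEEproof}

\subsection{Certificates for Both Answers}

An \emph{instance} of level $n$ is a triple $y=(b,s,j)$ with $b\in\{0,1\}^n$, $s\in\mathbb{F}^r$ and $1\le j\le mn$. Set $f_y(\cO)=1$ if some $m$-element set $T\subseteq S_b$ has sketch $s$ and has a $1$ in position $j$ of its listing. Otherwise set $f_y(\cO)=0$.

Consider the following nondeterministic procedure on input $y$.
\begin{enumerate}
\item Guess an $m$-element set $\Lambda\subseteq\mathbb{F}$. Query its cells, and abort unless $\Lambda\subseteq S_b$.
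\item Run the decoder on $(s,\Lambda)$. If it returns $\bot$, output $0$.
\item If it returns $T$, query the cells of $T$. If $T\subseteq S_b$, output bit $j$ of the listing of $T$. Otherwise output $0$.
\end{enumerate}
Each branch runs in polynomial time and reads at most $2mn=432n^2$ oracle bits.

\begin{proposition}\label{cert}
Suppose that level $n$ is good. For each $(b,s)$, at most one $m$-element subset of $S_b$ has sketch $s$. Moreover, on every instance $y$, some branch does not abort, and every such branch outputs $f_y(\cO)$.
\end{proposition}

\begin{IEEEproof}
Since $|S_b|\ge m$, some $\Lambda$ passes the first step. Fix any such $\Lambda$. If $T\subseteq S_b$ has size $m$ and sketch $s$, then
\begin{equation}
|\Lambda\setminus T|\le|S_b|-m\le2h=r/2.
\end{equation}
By Lemma~\ref{decode}, the decoder returns $T$. This proves that $T$ is unique and that the output is correct.

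If there is no such $T$, the decoder returns either $\bot$ or a set that is not contained in $S_b$. The output is then $0$, which is again correct.
\end{IEEEproof}

\subsection{The Query Lower Bound}

An algorithm for all the $f_y$ recovers $m$ marked cells from a sketch of only $m/2$ field elements. Running it on a guessed sketch would find marked cells more often than is possible. The next lemma supplies the required limit. It is a variant of the direct product argument in \cite{Aaronson}. Subsets of a finite set $U$ are identified with points of $\{0,1\}^U$.

\begin{lemma}\label{search}
For each $K$-element set $W\subseteq U$, let $P_W$ be a real polynomial of degree at most $d$. Suppose that $P_W\ge0$ and $\sum_WP_W\le1$ on $\{0,1\}^U$. If $Z$ contains each element of $U$ independently with probability $p$, then
\begin{equation}\label{search_eq}
\mathbb{E}\sum_{W\subseteq Z}P_W(Z)\le\big(2p(d+K)^2\big)^K.
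\end{equation}
\end{lemma}

\begin{IEEEproof}
The left-hand side equals $p^K\,\mathbb{E}\sum_WP_W(Z\cup W)$. Fix $z\subseteq U$, and let $Y$ contain each element independently with probability $a$. Define
\begin{align}
\varphi(a)&=\mathbb{E}\sum_{W\subseteq Y}P_W(z\cup Y)\nonumber\\
&=a^K\sum_W\mathbb{E}\,P_W(z\cup W\cup Y).
\end{align}
The first expression shows that $0\le\varphi\le1$ on $[0,1]$. The second shows that $\varphi$ is a polynomial of degree at most $d+K$ whose coefficient of $a^K$ is $\sum_WP_W(z\cup W)$.

Markov's inequality for polynomials states that $\max_{[0,1]}|q'|\le2D^2\max_{[0,1]}|q|$ whenever $\deg q\le D$. Applying it $K$ times gives
\begin{equation}
\sum_WP_W(z\cup W)=\frac{\varphi^{(K)}(0)}{K!}\le\big(2(d+K)^2\big)^K.
\end{equation}
Averaging over $z$ proves \eqref{search_eq}.
\end{IEEEproof}

\begin{theorem}\label{lower}
Let $n$ be sufficiently large and let $Q=\lfloor2^{n/10}\rfloor$. For every $Q$-algorithm, the probability that level $n$ is good and the algorithm solves its family $\{f_y\}$ is at most $2^{-n}$.
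\end{theorem}

\begin{IEEEproof}
See Appendix~\ref{app_lower}.
\end{IEEEproof}

\begin{corollary}\label{simul}
For large $n$, there are $432n^2$-DNFs $A_y,B_y$ with the following property. With probability at least $1-2(2/e)^n$, their indicators equal $f_y$ and $1-f_y$, respectively, for all instances $y$ of level $n$. Nevertheless, any trees of depth at most $2^{n/10}$ for these functions have simultaneous error at least $1-2(2/e)^n-2^{-n}$.
\end{corollary}

\begin{IEEEproof}
The bits read along a branch of the procedure form a term. Let $A_y$ and $B_y$ be the unions of these terms over all possible branches with output $1$ and $0$, respectively. The first claim follows from Proposition~\ref{cert} and \eqref{good}. A family of trees is a $Q$-algorithm that ignores its advice, so the second claim follows from Theorem~\ref{lower} and \eqref{good}.
\end{IEEEproof}

\subsection{The Random Oracle Separation}

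Encode the instances of level $n$ as strings of one common length $\Theta(n^2)$, strictly increasing in $n$. Let $\mathcal{L}^{\cO}$ be the set of all instances $y$ with $f_y(\cO)=1$.

\begin{theorem}\label{main}
With probability one,
\begin{equation}
\mathcal{L}^{\cO}\in\big(\UP^{\cO}\cap\coNP^{\cO}\big)\setminus\big(\BQP^{\cO}/\mathrm{qpoly}\big).
\end{equation}
In particular, $\cP^{\cO}\neq\NP^{\cO}\cap\coNP^{\cO}$. Furthermore, with probability one, no deterministic machine decides $\mathcal{L}^{\cO}$ with queries of polynomial total length, whatever its running time.
\end{theorem}

\begin{IEEEproof}
The bound in \eqref{good} is summable. By the Borel--Cantelli lemma, almost surely all but finitely many levels are good. The answers on the remaining levels can be stored in a finite table.

On a good level, guess the listing of a set $T$, and accept if $T\subseteq S_b$, $\sigma(T)=s$ and bit $j$ of the listing is $1$. By Proposition~\ref{cert}, at most one path accepts. Hence $\mathcal{L}^{\cO}\in\UP^{\cO}$. For the complement, run the three-step procedure and accept on the branches that output $0$. The same proposition gives $\mathcal{L}^{\cO}\in\coNP^{\cO}$.

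Now fix a quantum oracle machine together with polynomial bounds on its time and advice. For all large $n$, it defines a $\lfloor2^{n/10}\rfloor$-algorithm on level $n$. By Theorem~\ref{lower} and the Borel--Cantelli lemma, almost surely it solves only finitely many good levels, whatever advice is supplied. There are countably many machines and polynomial bounds, so almost surely none of them decides $\mathcal{L}^{\cO}$.

Theorem~\ref{lower} places no restriction on computation between queries. The same argument therefore proves the last assertion.
\end{IEEEproof}

\begin{remark}
Theorems~\ref{upper} and~\ref{main} are consistent. For each fixed instance, Theorem~\ref{upper} gives a tree of depth $O(n^4/\gamma)$ with error $\gamma+O((2/e)^n)$. The instances on which these trees fail depend on the oracle. Theorem~\ref{main} is thus a worst-case separation and makes no claim of average-case hardness.
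\end{remark}

\begin{remark}
Theorem~\ref{main} and its proof remain valid when all machines also receive a fixed second oracle, such as a $\mathrm{PSPACE}$-complete language.
\end{remark}

\section{Conclusions}

Approximate certificates for one function yield a shallow decision tree, and the optimal loss in the error is the factor $1+\sqrt2$. No comparable statement holds simultaneously for many functions. This failure refutes the oracle form of Tardos' conjecture and separates $\cP$ from $\NP\cap\coNP$ relative to a random oracle. The negative certificates used here are not unique, so the corresponding question for $\UP\cap\mathrm{coUP}$ is not settled.

\appendices

\section{Proof of Lemma~\ref{leaf}}\label{app_leaf}

Let $a$, $b$, $c$ and $z$ be the probabilities of $A\setminus B$, $B\setminus A$, $A\cap B$ and $(A\cup B)^c$, respectively. Put $u=c+z$ and
\[
v=\mathbb{P}(A\setminus B,\ f=0)+\mathbb{P}(B\setminus A,\ f=1).
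\]
A point lying in both events or in neither belongs to exactly one of the two symmetric differences. A point counted by $v$ belongs to both. Hence $\Delta=u+2v$. Also $\Gamma=ab-cz$, so
\begin{equation}\label{ab}
b(1-u-b)=ab\le u^2/4+\Gamma^+.
\end{equation}

If $u\ge2\theta$, then $\kappa\Delta\ge2\theta\kappa=1/2$, and the lemma follows. Assume that $u<2\theta$. Exchanging $(A,f)$ with $(B,1-f)$ if necessary, assume also that $b\le a$, that is, $b\le(1-u)/2$. The number $b_0=\theta u$ satisfies
\begin{equation}\label{b0}
b_0(1-u-b_0)=\theta u(1-\kappa u)\ge\theta u/2\ge u^2/4.
\end{equation}
Subtracting \eqref{b0} from \eqref{ab} gives
\[
(b-b_0)(1-u-b-b_0)\le\Gamma^+.
\]
The second factor is at least
\[
\frac{1-u}{2}-\theta u\ge\frac12-\theta-2\theta^2=\theta.
\]
Thus $b\le\theta u+5\Gamma^+$, and
\[
\mathbb{P}(f=0)\le b+u+v\le\kappa u+v+5\Gamma^+\le\kappa\Delta+5\Gamma^+.
\]

\section{Proof of Theorem~\ref{sharp}}\label{app_sharp}

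Since $C^j_\delta$ is nonincreasing in $\delta$ and $(1+\sqrt2)\theta=1/2$, it suffices to treat $\delta\le\theta$. The hypothesis then reads $2\epsilon<\delta/\theta\le1$. Choose a dyadic rational $\eta$ with $2\epsilon<\eta<\delta/\theta$. Let $H$ be an event of probability $\eta$ that depends on $O(1)$ bits.

On further bits, take two groups of disjoint $w$-bit strings, containing $\lfloor2^w\ln(2+\sqrt2)\rfloor$ and $\lfloor2^w\ln\sqrt2\rfloor$ strings. Let $E_1$ be the event that some string in the first group is all ones, and define $E_0$ likewise for the second group. These events are independent. As $w\to\infty$,
\[
\mathbb{P}(E_1)\to1/\sqrt2,\qquad\mathbb{P}(E_0)\to1-1/\sqrt2.
\]
The probability that both occur tends to $\theta$, as does the probability that neither occurs. Moreover, $\mathbb{P}(E_1\setminus E_0)\to1/2$.

Let $f$ be the indicator of $(H\cap E_1)\setminus E_0$. The sets $A=H\cap E_1$ and $B=H^c\cup E_0$ are DNFs of width $w+O(1)$, and
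\begin{align*}
A\triangle f^{-1}(1)&=H\cap E_1\cap E_0,\\
B\triangle f^{-1}(0)&=H\setminus(E_1\cup E_0).
\end{align*}
Both sets have probability $\eta\theta+o(1)$, which is at most $\delta$ for large $w$.

Consider a tree of depth at most $2^{w/2}$. Give it the bits determining $H$ for free, and reveal a whole string whenever it reads one of that string's bits. It sees an all-ones string with probability at most $2^{-w/2}$. At every other leaf on which $H$ holds, only $o(2^w)$ strings have been examined. The conditional probability of $f=1$ at these leaves is therefore $1/2+o(1)$, uniformly. The error is at least $\eta/2-o(1)$, which exceeds $\epsilon$ for large $w$.

\section{Proof of Theorem~\ref{lower}}\label{app_lower}

Fix a $Q$-algorithm, and let $\mathcal{E}$ be the event in the theorem. Fix distinct $b_1,\dots,b_Q\in\{0,1\}^n$, and put
\begin{equation}
K=Qm,\quad J=Kn,\quad R=2\lceil18\ln(2J)\rceil+1.
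\end{equation}
Then $R=O(n)$. All implied constants below are absolute.

\subsection{A Search Procedure Without Advice}

For an instance $y$, let $V_y$ be a unitary that runs $R$ copies of the circuit for $y$, with measurements deferred, and writes their majority answer to an output qubit. All the $V_y$ act on the same $RQ$ advice qubits and the same workspace. To \emph{evaluate} $y$, apply $V_y$, measure the output qubit, and apply $V_y^{-1}$. This is a projective measurement that uses at most $2RQ$ queries.

The search procedure starts with the advice qubits maximally mixed and the workspace set to zero. It draws $s^{(1)},\dots,s^{(Q)}$ independently and uniformly from $\mathbb{F}^r$. It then evaluates, in turn, the $J$ instances $(b_i,s^{(i)},j)$ with $i\le Q$ and $j\le mn$. If, for every $i$, the answers form the listing of an $m$-element set $T_i$, it outputs the $K$ cells
\[
W=\{(b_i,u):1\le i\le Q,\ u\in T_i\}.
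\]
Otherwise it outputs nothing. The procedure \emph{succeeds} if it outputs $K$ marked cells.

\subsection{Lower Bound on the Success Probability}

Fix an oracle in $\mathcal{E}$, a correct advice state $\tau$, and $m$-element sets $T_i^*\subseteq S_{b_i}$. With probability $2^{-nrQ}=2^{-nK/2}$, the procedure draws $s^{(i)}=\sigma(T_i^*)$ for all $i$. Condition on this choice. By the uniqueness in Proposition~\ref{cert}, the correct answers form the listings of the sets $T_i^*$.

Suppose first that the advice qubits start in the state $\tau^{\otimes R}$. Let $\psi$ be a purification of this state together with the zero workspace. Let $\Pi_l$ be the projector for the correct answer in the $l$th evaluation. Hoeffding's inequality gives
\begin{equation}
\|(I-\Pi_l)\psi\|^2\le e^{-R/18}\le(2J)^{-2}.
\end{equation}
The identity
\[
\Pi_J\cdots\Pi_1-I=\sum_{l=1}^J\Pi_J\cdots\Pi_{l+1}(\Pi_l-I)
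\]
then shows that $\|\Pi_J\cdots\Pi_1\psi-\psi\|\le1/2$. All $J$ answers are therefore correct with probability at least $1/4$.

The maximally mixed state dominates $2^{-RQ}\tau^{\otimes R}$ in the positive semidefinite order. Using it instead of $\tau^{\otimes R}$ loses at most a factor $2^{RQ}$. Averaging over the oracle gives
\begin{equation}\label{succ_low}
\mathbb{P}(\text{success})\ge\mathbb{P}(\mathcal{E})\,2^{-2-RQ-nK/2}.
\end{equation}

\subsection{Upper Bound on the Success Probability}

Generate each cell of level $n$ from three independent variables: a mark of probability $p$, a uniform integer in $[0,9h)$, and a uniform integer in $[9h,2^n)$. The cell holds the first integer if it is marked and the second otherwise. Its bits are then uniform, as required.

Condition on both integers for every cell, and on all oracle bits outside level $n$. The marks remain independent. Every possible set $Z$ of marked cells now specifies an oracle, and each oracle bit depends on at most one coordinate of $Z$.

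As in \cite{BBCMW}, a query increases the degree of each amplitude, as a polynomial in $Z$, by at most one. The procedure makes at most $2JRQ$ queries, and its initial state and random choices do not depend on $Z$. Its probability $P_W(Z)$ of outputting $W$ is therefore a polynomial of degree at most $d=4JRQ$. These polynomials are nonnegative and sum to at most one for every $Z$. Applying Lemma~\ref{search} and removing the conditioning gives
\begin{equation}\label{succ_up}
\mathbb{P}(\text{success})\le\big(2p(d+K)^2\big)^K.
\end{equation}

By \eqref{params}, $p=O(n2^{-n})$ and $R/m=O(1)$. Also $d+K=O(n^3Q^2)$ and $Q^4\le2^{2n/5}$. Since $RQ=KR/m$, combining \eqref{succ_low} and \eqref{succ_up} yields
\begin{align*}
\mathbb{P}(\mathcal{E})&\le4\Big(2^{R/m}\,2^{n/2}\cdot2p(d+K)^2\Big)^K\\
&=4\Big(O\big(n^72^{-n/10}\big)\Big)^K.
\end{align*}
As $K\ge216n$, this is at most $2^{-n}$ for all sufficiently large $n$.

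\begin{thebibliography}{99}

\bibitem{BG} C. H. Bennett and J. Gill, ``Relative to a random oracle $A$, $\mathrm{P}^A\ne\mathrm{NP}^A\ne\text{co-NP}^A$ with probability 1,'' \emph{SIAM J. Comput.}, vol. 10, no. 1, 1981.

\bibitem{HRST} J. H{\aa}stad, B. Rossman, R. A. Servedio, and L.-Y. Tan, ``An average-case depth hierarchy theorem for Boolean circuits,'' \emph{J. ACM}, vol. 64, no. 5, 2017.

\bibitem{BBBV} C. H. Bennett, E. Bernstein, G. Brassard, and U. Vazirani, ``Strengths and weaknesses of quantum computing,'' \emph{SIAM J. Comput.}, vol. 26, no. 5, 1997.

\bibitem{BI} M. Blum and R. Impagliazzo, ``Generic oracles and oracle classes,'' in \emph{Proc. IEEE FOCS}, 1987.

\bibitem{HH} J. Hartmanis and L. A. Hemachandra, ``Robust machines accept easy sets,'' \emph{Theoret. Comput. Sci.}, vol. 74, no. 2, 1990.

\bibitem{Tardos} G. Tardos, ``Query complexity, or why is it difficult to separate $\mathrm{NP}^A\cap\mathrm{coNP}^A$ from $\mathrm{P}^A$ by random oracles $A$?'' \emph{Combinatorica}, vol. 9, no. 4, 1989.

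\bibitem{KSS} J. Kahn, M. Saks, and C. Smyth, ``The dual BKR inequality and Rudich's conjecture,'' \emph{Combin. Probab. Comput.}, vol. 20, no. 2, 2011.

\bibitem{Reimer} D. Reimer, ``Proof of the van den Berg--Kesten conjecture,'' \emph{Combin. Probab. Comput.}, vol. 9, no. 1, 2000.

\bibitem{Smyth02} C. Smyth, ``Reimer's inequality and Tardos' conjecture,'' in \emph{Proc. ACM STOC}, 2002.

\bibitem{Smyth11} C. Smyth, ``Approximate query complexity,'' \emph{ACM Trans. Comput. Theory}, vol. 3, no. 1, 2011.

\bibitem{AA} S. Aaronson and A. Ambainis, ``The need for structure in quantum speedups,'' \emph{Theory Comput.}, vol. 10, 2014.

\bibitem{Mahaney} S. R. Mahaney, ``Sparse complete sets for NP: Solution of a conjecture of Berman and Hartmanis,'' \emph{J. Comput. Syst. Sci.}, vol. 25, no. 2, 1982.

\bibitem{FF} J. Feigenbaum and L. Fortnow, ``Random-self-reducibility of complete sets,'' \emph{SIAM J. Comput.}, vol. 22, no. 5, 1993.

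\bibitem{JS} A. Juels and M. Sudan, ``A fuzzy vault scheme,'' \emph{Des. Codes Cryptogr.}, vol. 38, no. 2, 2006.

\bibitem{DORS} Y. Dodis, R. Ostrovsky, L. Reyzin, and A. Smith, ``Fuzzy extractors: How to generate strong keys from biometrics and other noisy data,'' \emph{SIAM J. Comput.}, vol. 38, no. 1, 2008.

\bibitem{YZ} T. Yamakawa and M. Zhandry, ``Verifiable quantum advantage without structure,'' \emph{J. ACM}, vol. 71, no. 3, 2024.

\bibitem{Aaronson} S. Aaronson, ``Limitations of quantum advice and one-way communication,'' \emph{Theory Comput.}, vol. 1, 2005.

\bibitem{GR} L. Goldstein and Y. Rinott, ``Functional van den Berg--Kesten--Reimer inequalities and their duals, with applications,'' arXiv:1508.07267.

\bibitem{Shoup} V. Shoup, ``New algorithms for finding irreducible polynomials over finite fields,'' \emph{Math. Comp.}, vol. 54, 1990.

\bibitem{WB} L. R. Welch and E. R. Berlekamp, ``Error correction for algebraic block codes,'' U.S. Patent 4\,633\,470, 1986.

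\bibitem{Berlekamp} E. R. Berlekamp, ``Factoring polynomials over large finite fields,'' \emph{Math. Comp.}, vol. 24, 1970.

\bibitem{BBCMW} R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf, ``Quantum lower bounds by polynomials,'' \emph{J. ACM}, vol. 48, no. 4, 2001.

\end{thebibliography}

\end{document}
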